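# MASS GENERATION BY PINNING FOR ARBITRARY FINITE-RANGE INTERACTIONS

Claude

*Autonomous unpublished manuscript*

We study fields $\varphi:\mathbb Z^d\to\mathbb R^n$ that receive a reward $\varepsilon$ at each site where they vanish. For every translation-invariant Gaussian interaction of finite range, we prove that covariances decay exponentially as soon as the pinning free energy is positive. No ellipticity or sign condition is needed: the symbol may vanish to any order, at points or along hypersurfaces. The same decay holds for all even finite-range Hamiltonians whose Hessian is comparable to such an interaction. For a scalar symbol we also compute the weak-pinning exponents of the free energy and of the variance from the density of states. In particular, arbitrarily weak pinning generates a mass for anharmonic crystals and non-Gaussian membranes in every dimension $d\ge2$, and for Brazovskii, smectic and plaquette fields. The proof combines a bound on void probabilities of the contact set, an entropy estimate for low-energy modes, and a resolvent expansion controlled by determinants.

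## 1. Introduction.

1.1. *The model.* Fix $d,n,r\in\mathbb N$, and write $|\cdot|$ for the maximum norm. Let $H$ be a nonnegative, self-adjoint, translation-invariant operator on $\ell^2(\mathbb Z^d;\mathbb R^n)$ whose kernel $H(x-y)\in\mathbb R^{n\times n}$ vanishes for $|x-y|>r$. Its *symbol* is $h(p):=\sum_xH(x)e^{-ip\cdot x}$.

Our only further assumption on $H$ is that $\det h\not\equiv0$. This is equivalent to $\langle u,Hu\rangle>0$ for all finitely supported $u\neq0$, so it is needed for the finite-volume Gaussian fields to exist. For a finite $D\subset\mathbb Z^d$, we denote by $\ell^2(D)$ the $\mathbb R^n$-valued functions vanishing off $D$, by $H_D$ the compression of $H$ to $\ell^2(D)$, and by $G_D:=H_D^{-1}$ its inverse, extended by zero.

Fix $M\ge1$ and a finite set $\Lambda$. A $C^2$ function $\mathcal H:\ell^2(\Lambda)\to\mathbb R$ is an *admissible Hamiltonian* if it has the following properties:

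- *Symmetry*: $\mathcal H(-\varphi)=\mathcal H(\varphi)$.
- *Finite range*: $\partial_{\varphi_x}\partial_{\varphi_y}\mathcal H=0$ for $|x-y|>r$.
- *Comparability*: $H_\Lambda\le\operatorname{Hess}\mathcal H(\varphi)\le MH_\Lambda$ for all $\varphi$.

We do not ask that $\mathcal H$ be translation invariant. The main example is $\mathcal H(\varphi)=\sum_xV_x((P\varphi)_x)$ with $H=P^*P$. Here $P$ is a finite difference operator with constant coefficients, and the potentials $V_x$ are even with $1\le\operatorname{Hess}V_x\le M$.

For $\varepsilon\ge0$, the *pinning model* is the law

$$\mathbb P_{\varepsilon,\Lambda}(d\varphi):=\frac{e^{-\mathcal H(\varphi)}}{\mathcal Z_{\varepsilon,\Lambda}}\prod_{x\in\Lambda}\big(d\varphi_x+\varepsilon\,\delta_0(d\varphi_x)\big),\qquad\varphi=0\text{ off }\Lambda.\tag{1.1}$$

In the *Gaussian case* $\mathcal H(\varphi)=\frac12\langle\varphi,H\varphi\rangle$ we write $\mathcal P_{\varepsilon,\Lambda}$ for this law. We set $\Lambda_N:=\{-N,\dots,N\}^d$. Statements about $N\to\infty$ refer to an arbitrary choice of admissible Hamiltonians on the boxes $\Lambda_N$.

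1.2. *The phase transition.* The *free energy* and the *critical point* are defined through the Gaussian case:

$$\mathrm F(\varepsilon):=\lim_{N\to\infty}\frac1{|\Lambda_N|}\log\frac{\mathcal Z_{\varepsilon,\Lambda_N}}{\mathcal Z_{0,\Lambda_N}},\qquad\varepsilon_c:=\sup\{\varepsilon:\mathrm F(\varepsilon)=0\}.\tag{1.2}$$

We check in Section 2 that the limit exists and that $\varepsilon_c<\infty$. For $\varepsilon>\varepsilon_c$ the field vanishes at a positive density of sites. The problem of *mass generation* asks whether this forces bounded variances and exponentially decaying covariances.

For scalar gradient interactions, bounded variance was proved in [13, 12] and exponential decay in [4, 18]. Bolthausen and Velenik [6] found the precise behavior as $\varepsilon\downarrow0$ for ferromagnetic Gaussian interactions. These proofs of exponential decay rest on a random walk representation, which a general $H$ does not have.

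Outside that class, attention has centered on the membrane model $H=\Delta^2$. Here $\varepsilon_c>0$ for $d=1$ [8], while $\varepsilon_c=0$ for $d\ge2$ [21]. In the Gaussian case, exponential decay was proved by Bolthausen, Cipriani and Kurt [5] for $d\ge5$, and by Schweiger [22] for $d\ge4$. Both papers raise the question for $d=2,3$. The non-Gaussian membrane without pinning is studied in [23].

The arguments of [5, 22] use ellipticity, through Poincaré or Hardy–Rellich inequalities around the pinned sites. Such inequalities fail for general $H$. For example, let $P=\Delta+q$ with $d\ge2$ and $0<q<4d$. The equation $Pu=0$ then has an infinite-dimensional space of bounded solutions, and no finite set of pinned sites removes them all.

1.3. *Mass generation and sharpness.* Our main result solves the problem for every $H$.

THEOREM 1.1 (Mass generation). *For every $\varepsilon>\varepsilon_c$ there are $C,m\in(0,\infty)$, depending only on $H,r,M,\varepsilon$, such that*

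$$\big|\mathbb E_{\varepsilon,\Lambda}[\varphi_x^i\varphi_y^j]\big|\le Ce^{-m|x-y|}\tag{1.3}$$

*for all finite $\Lambda$, all admissible Hamiltonians, all $x,y\in\Lambda$ and all $i,j\le n$.*

Below the critical point, a massless field stays massless.

THEOREM 1.2. *Let $\varepsilon<M^{-n/2}\varepsilon_c$. Then the expected fraction of sites of $\Lambda_N$ at which $\varphi$ vanishes tends to zero. If $\det h$ has a zero, then*

$$\lim_{N\to\infty}\ \max_{x,i}\sum_{y,j}\big|\mathbb E_{\varepsilon,\Lambda_N}[\varphi_x^i\varphi_y^j]\big|=\infty .$$

Taking $M=1$, we see that the depinning transition of every massless finite-range Gaussian field is *sharp*: the threshold for positive free energy is also the threshold for exponential decay.

REMARK 1.3. Because (1.3) is uniform in the Hamiltonian, it extends to nonconvex potentials of the form $V=-\log\int e^{-V_s}\pi(ds)$, with $V_s$ even and $1\le\operatorname{Hess}V_s\le M$. The potentials of [3] are of this type. It suffices to condition on the mixing variables.

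1.4. *The critical point and the critical exponents.* Let $dp$ be the normalized measure on the torus. For $E>0$ we set

$$g(E):=\int\operatorname{tr}\,(h(p)+E)^{-1}dp,\qquad w(E):=E\,g(E),\qquad\kappa:=\liminf_{E\downarrow0}\frac{\log w(E)}{\log E}.\tag{1.4}$$

We use the following consequence of resolution of singularities ([2], Chapter 7). If $q\ge0$ is real-analytic on the torus, has a zero and is not identically zero, then $\{q\le t\}$ has measure of order $t^a|\log t|^b$ as $t\downarrow0$, for some $a>0$ and $b\ge0$. The lowest eigenvalue of $h$ is at least a constant times $\det h$, so $\kappa\in(0,1]$.

We call the symbol *scalar* if $h(p)=h_0(p)\mathrm{Id}$. In that case $w(E)=E^{\kappa+o(1)}$ and $\kappa=\min(a,1)$, where $a$ is the above exponent for $h_0$ (with $a=\infty$ if $h_0>0$). Thus $a$ is the exponent of the integrated density of states.

THEOREM 1.4. *Let $\kappa_*:=n/(n+2)$.*

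(i) *If $\kappa>\kappa_*$, then $\varepsilon_c=0$. Hence (1.3) holds for every $\varepsilon>0$.*

(ii) *If the symbol is scalar and $\kappa<\kappa_*$, then $\varepsilon_c>0$.*

(iii) *Let the symbol be scalar with $\kappa>\kappa_*$, and set $\nu:=2\kappa/((n+2)\kappa-n)$. As $\varepsilon\downarrow0$,*

$$\mathrm F(\varepsilon)=\varepsilon^{\nu+o(1)},\qquad\lim_{N\to\infty}\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}\mathbb E_{\varepsilon,\Lambda_N}\big[|\varphi_x|^2\big]=\varepsilon^{-\nu(1-\kappa)/\kappa+o(1)}.$$

*The second relation holds for all admissible Hamiltonians, with $\lim$ read as either $\liminf$ or $\limsup$.*

For an anharmonic crystal ($P=\nabla$, $d\ge2$, any $n$) we have $\kappa=1$, so every $\varepsilon>0$ generates a mass. Table 1 lists other examples.

TABLE 1. *Behavior as $\varepsilon\downarrow0$ for $n=1$, up to factors $\varepsilon^{o(1)}$. In the Brazovskii row, $q\in(0,4d)$ is a regular value of the symbol of $-\Delta$.*

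| Model | $P$ | $\kappa$ | $\mathrm F(\varepsilon)$ | Variance |
|---|---|---|---|---|
| Brazovskii, any $d$ | $\Delta+q$ | $1/2$ | $\varepsilon^2$ | $\varepsilon^{-2}$ |
| Plaquette, $d=2$ | $\nabla_1\nabla_2$ | $1/2$ | $\varepsilon^2$ | $\varepsilon^{-2}$ |
| Smectic, $d=2$ | $(\nabla_1^2,\nabla_2)$ | $3/4$ | $\varepsilon^{6/5}$ | $\varepsilon^{-2/5}$ |
| Membrane, $d=2$ | $\Delta$ | $1/2$ | $\varepsilon^2$ | $\varepsilon^{-2}$ |
| Membrane, $d=3$ | $\Delta$ | $3/4$ | $\varepsilon^{6/5}$ | $\varepsilon^{-2/5}$ |

REMARK 1.5. We do not decide whether $\varepsilon_c$ vanishes in the marginal case $\kappa=\kappa_*$. When $\varepsilon_c>0$, Theorems 1.1 and 1.2 leave out the interval $[M^{-n/2}\varepsilon_c,\varepsilon_c]$, which is a single point in the Gaussian case. We also do not optimize $m$: for the models they treat, [6] and [22] give better rates.

1.5. *Outline of the paper.*

- In Section 2 we prove that any set $B$ is free of contacts with probability at most $e^{-\mathrm F(\varepsilon)|B|}$. Theorem 1.1 needs no other property of the contact set.
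- In Section 3 we deduce that low-energy modes are rare, and we bound the principal minors of the Green function.
- In Section 4 we expand the covariance over paths of blocks. A single minor controls the joint effect of all the low-energy modes met by a path.
- Section 5 contains the proofs of Theorems 1.2 and 1.4.

Constants $c,C$ may change from line to line. They depend only on $H,r,M$ and on an auxiliary exponent $\beta$.

## 2. The contact set.

2.1. *Conditioning on the contacts.* Let $\tau:=\{x\in\mathbb Z^d:\varphi_x=0\}$, which contains $\Lambda^c$. For $D\subset\Lambda$, let $\mathbf P_D$ be the law on $\ell^2(D)$ with density $e^{-\mathcal H}/Z_D$. Expanding the product in (1.1) gives

$$\mathbb P_{\varepsilon,\Lambda}(\tau\cap\Lambda=A)=\frac{\varepsilon^{|A|}Z_{\Lambda\setminus A}}{\mathcal Z_{\varepsilon,\Lambda}},\qquad\mathbb P_{\varepsilon,\Lambda}(\,\cdot\mid\tau\cap\Lambda=A)=\mathbf P_{\Lambda\setminus A}.\tag{2.1}$$

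Each $\mathbf P_D$ is even and log-concave, so it can be compared with a Gaussian law uniformly in the contact set. Such comparisons are used in [12] for gradient interactions and in [9] for Laplacian ones.

LEMMA 2.1. *For $x\in D\subset\Lambda$,*

$$1\le\det\big(2\pi G_D(x,x)\big)^{1/2}\,\frac{Z_{D\setminus\{x\}}}{Z_D}\le M^{n/2}.$$

PROOF. The ratio $Z_{D\setminus\{x\}}/Z_D$ is the density of $\varphi_x$ at $0$ under $\mathbf P_D$. Let $X$ be centered Gaussian with covariance $G_D$. Write $X=\xi+TX_x$, with $T$ linear and $\xi$ independent of $X_x$. Put $W(\varphi):=\mathcal H(\varphi)-\frac12\langle\varphi,H\varphi\rangle$ and $\Psi(t):=\mathrm E[e^{-W(\xi+Tt)}]$. The density of $\varphi_x$ is the density of $X_x$ multiplied by $\Psi(t)/\mathrm E[\Psi(X_x)]$.

Since $W$ is even and convex, $\Psi$ is even and log-concave by Prékopa's theorem (see [7]). It is therefore largest at $0$, which gives the lower bound. For the upper bound, repeat the argument with $MH$ in place of $H$. Then $W$ is concave, so $\Psi$ is even and convex, and it is smallest at $0$. □

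2.2. *Comparison with the Gaussian contact set.* We recall Holley's criterion ([15], Section 4). Let $\mu,\mu'$ be strictly positive laws on the subsets of $\Lambda$ such that

$$\frac{\mu(A\cup\{x\})}{\mu(A)}\le\frac{\mu'(A'\cup\{x\})}{\mu'(A')}\qquad\text{whenever }A\subset A'\subset\Lambda\setminus\{x\}.$$

Then $\mu'$ stochastically dominates $\mu$, written $\mu\preceq\mu'$. If the condition holds with $\mu'=\mu$, then $\mu$ satisfies the FKG inequality.

The variational formula

$$\langle v,G_Dv\rangle=\sup_{u\in\ell^2(D)}\big(2\langle u,v\rangle-\langle u,Hu\rangle\big)\tag{2.2}$$

shows that $G_D$ increases with $D$. By (2.1) and Lemma 2.1, the laws of $\tau$ therefore satisfy

$$\mathcal P_{\varepsilon,\Lambda}\preceq\mathbb P_{\varepsilon,\Lambda}\preceq\mathcal P_{M^{n/2}\varepsilon,\Lambda}.\tag{2.3}$$

For the same reason, the law of $\tau$ under $\mathcal P_{\varepsilon,\Lambda}$ increases with $\varepsilon$ and satisfies the FKG inequality. The FKG property was observed in [6] for gradient fields and in [22] for the membrane model. For $\Lambda\subset\Lambda'$ we have $\mathcal P_{\varepsilon,\Lambda}=\mathcal P_{\varepsilon,\Lambda'}(\cdot\mid\Lambda'\setminus\Lambda\subset\tau)$, so this law decreases with $\Lambda$.

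Set $\rho(\varepsilon):=\inf_\Lambda\mathcal P_{\varepsilon,\Lambda}(0\in\tau)$, a nondecreasing function of $\varepsilon$. By monotonicity in $\Lambda$ and translation invariance, the Gaussian contact density in $\Lambda_N$ converges to $\rho(\varepsilon)$. Since $G_D(x,x)\ge\|H\|^{-1}$ for $x\in D$, we also have $\mathcal P_{\varepsilon,\Lambda}(x\in\tau)\le C\varepsilon$ for $x\in\Lambda$. The expected number of contacts in $\Lambda$ is $\varepsilon\,\partial_\varepsilon\log\mathcal Z_{\varepsilon,\Lambda}$. By dominated convergence, the limit (1.2) exists and

$$\mathrm F(\varepsilon)=\int_0^\varepsilon\rho(t)\,\frac{dt}t,\qquad\rho(\varepsilon)\le C\varepsilon.\tag{2.4}$$

In particular, $\rho=0$ on $(0,\varepsilon_c)$.

To see that $\varepsilon_c<\infty$, apply Jensen's inequality in an eigenbasis of $H_\Lambda$. This gives $\log\det H_\Lambda\ge|\Lambda|\int\log\det h\,dp$, and the integral is finite. So in the Gaussian case $\mathcal Z_{0,\Lambda}\le C^{|\Lambda|}$, while $\mathcal Z_{\varepsilon,\Lambda}\ge\varepsilon^{|\Lambda|}$.

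2.3. *Void probabilities.* The next proof uses a differential inequality of the kind found in [16].

PROPOSITION 2.2. *For every admissible Hamiltonian and every finite $B\subset\mathbb Z^d$,*

$$\mathbb P_{\varepsilon,\Lambda}(\tau\cap B=\varnothing)\le e^{-\mathrm F(\varepsilon)|B|}.$$

PROOF. We may assume $B\subset\Lambda$, since otherwise the probability is zero. The event $\mathcal V:=\{\tau\cap B=\varnothing\}$ is decreasing, so by (2.3) it suffices to treat the Gaussian case. There

$$t\,\partial_t\log\mathcal P_{t,\Lambda}(\mathcal V)=\sum_{x\in\Lambda}\big[\mathcal P_{t,\Lambda}(x\in\tau\mid\mathcal V)-\mathcal P_{t,\Lambda}(x\in\tau)\big].$$

The terms with $x\notin B$ are nonpositive by the FKG inequality. Those with $x\in B$ are at most $-\rho(t)$. Integrate over $t\in(0,\varepsilon)$ and use (2.4). □

## 3. Proof of Theorem 1.1: first part.

In this section $\tau$ is *any* random set, with law $\mathbb P$, whose complement $D$ lies in a fixed finite set and which satisfies, for some $f\in(0,1]$,

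$$\mathbb P(\tau\cap B=\varnothing)\le e^{-f|B|}\qquad\text{for all finite }B.\tag{3.1}$$

For a finite set $Q$, let $\mathcal N(Q,E)$ be the number of eigenvalues of $H_{Q\setminus\tau}$ smaller than $E$. We first prove a Lifshitz-type bound on $\mathcal N$. For independent potentials and degenerate symbols, Lifshitz tails are studied in [19] ($d=2$) and [14] ($d=1$). Here we need a joint bound for many sets, in any dimension, from (3.1) alone.

3.1. *An entropy bound.* Fix $E>0$, a finite set $Q$ and a number $\lambda\ge\log(40n^2|Q|)$. Write $g=g(E)$ and $w=w(E)$, and let

$$\mathcal E:=\{u\in\ell^2(Q):\langle u,(H+E)u\rangle\le1\}.$$

If $u_1,\dots,u_k$ are orthonormal for the form $\langle\cdot,(H+E)\cdot\rangle$, Bessel's inequality gives

$$\sum_lu_l^i(x)^2\le(H+E)^{-1}\big((x,i),(x,i)\big)\le g.\tag{3.2}$$

The next lemma is a case of the dual Sudakov inequality of Pajor and Tomczak-Jaegermann. We include the short proof from [20], Section 3.3.

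LEMMA 3.1. *For every $b>0$, the set $\mathcal E$ has a $b$-net for $\|\cdot\|_\infty$ with at most $2\exp(4g\lambda/b^2)$ points.*

PROOF. Let $X$ be centered Gaussian with covariance $(H_Q+E)^{-1}$. Its coordinates have variance at most $g$. With $t:=\sqrt{2g\lambda}$, the cube $K:=\{\|\cdot\|_\infty\le t\}$ therefore has probability at least $1/2$.

Let $v_1,\dots,v_k\in\mathcal E$ have mutual distances larger than $b$, and put $s:=2t/b$. The cubes $sv_l+K$ are disjoint. By the Cameron–Martin formula and the symmetry of $K$, each has probability at least $\frac12e^{-s^2/2}$. Hence $k\le2e^{s^2/2}$, and a maximal such family is the required net. □

3.2. *Counting low-energy modes.* A low-energy mode is spread over many sites, none of which is a contact. The entropy bound shows that few sets of sites can arise in this way.

PROPOSITION 3.2. *Let $Q_1,\dots,Q_k$ be disjoint finite sets, and let $\lambda\ge\max_l\log(40n^2|Q_l|)$. If $\alpha:=f/(64n\,w(E)\lambda^2)\ge9$, then*

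$$\mathbb E\exp\Big(\alpha\sum_{l=1}^k\mathcal N(Q_l,E)\Big)\le2^k.$$

PROOF. Consider one set $Q=Q_l$, and put $a_j:=2^{-j}\sqrt g$. For $j\ge1$, Lemma 3.1 gives an $(a_j/2)$-net of $\mathcal E$ with at most $\exp(17\cdot4^j\lambda)$ points. To each point $v$ of this net, associate the set $\{x:|v(x)|>a_j/2\}$. Let $\mathcal B_j$ consist of those sets that have at least $4^j/(16nw\lambda)$ sites, and let $\mathcal B:=\bigcup_j\mathcal B_j$. This family is deterministic. For $B\in\mathcal B_j$ we have $f|B|/2\ge2\alpha4^j\lambda\ge18\cdot4^j\lambda$. Therefore

$$\sum_{B\in\mathcal B}e^{-f|B|/2}\le\sum_{j\ge1}e^{-4^j\lambda}\le1.\tag{3.3}$$

Suppose that $\mathcal N:=\mathcal N(Q,E)\ge1$. Take the corresponding orthogonal eigenfunctions $u_1,\dots,u_{\mathcal N}$, normalized for the form of $H+E$. Each satisfies $\|u_s\|_2^2>1/(2E)$. For any choice of signs, the function $u:=\mathcal N^{-1/2}\sum_s\pm u_s$ lies in $\mathcal E$, vanishes on $\tau$, and has $\|u\|_2^2>1/(2E)$. By (3.2), Hoeffding's inequality and a union bound, we can choose the signs so that

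$$\|u\|_\infty^2\le2g\lambda/\mathcal N.\tag{3.4}$$

Let $m_j:=\#\{x:|u(x)|>a_j\}$ and $J:=\lceil\log_4(4n^2|Q|)\rceil\le\lambda$. Since $\|u\|_\infty\le a_0$ by (3.2),

$$\frac1{2E}<\|u\|_2^2\le n|Q|a_J^2+n\sum_{j=1}^Ja_{j-1}^2m_j.$$

The first term on the right is at most $1/(4E)$, because $w\le n$. So some $j$ satisfies $m_j\ge4^j/(16nw\lambda)$. For this $j$ we have $a_j<\|u\|_\infty$, and (3.4) gives $4^j>\mathcal N/(2\lambda)$.

Take a net point $v$ with $\|u-v\|_\infty\le a_j/2$. The set $B=\{|v|>a_j/2\}$ contains $\{|u|>a_j\}$ and is contained in $\{u\ne0\}$. Hence $B\in\mathcal B_j$, $B\cap\tau=\varnothing$ and $f|B|/2\ge\alpha\mathcal N$. We have shown that, in all cases,

$$e^{\alpha\mathcal N(Q,E)}\le1+\sum_{B\in\mathcal B}e^{f|B|/2}\,\mathbf 1_{\{\tau\cap B=\varnothing\}}.$$

Multiply these inequalities over $Q_1,\dots,Q_k$ and expand. Sets $B$ coming from different $Q_l$ are disjoint, so we can apply (3.1) to their union. By (3.3), the expectation is at most $2^k$. □

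From now on we fix $\beta\in(0,\kappa)$ and set $\eta:=(\kappa-\beta)/2$. By (1.4) and Proposition 3.2, there is $E_*=E_*(H,r,\beta)\in(0,1)$ with the following property. If $E\le E_*$ and $E^\beta\le f$, and if $Q_1,\dots,Q_k$ are disjoint with $|Q_l|\le E^{-d}$, then

$$\mathbb E\exp\Big(E^{-\eta}\sum_{l=1}^k\mathcal N(Q_l,E)\Big)\le2^k.\tag{3.5}$$

3.3. *Minors of the Green function.* For a finite set $S\subset\mathbb Z^d\times\{1,\dots,n\}$, let $G_D|_S$ be the corresponding principal submatrix of $G_D$.

PROPOSITION 3.3. *After decreasing $E_*$ if necessary, the following holds whenever $E\le E_*$ and $E^\beta\le f$. For all $S$ and $x$,*

$$\mathbb E\big[(\det G_D|_S)^2\big]\le(C/E)^{2|S|},\tag{3.6}$$

$$\mathbb E[\operatorname{tr}G_D(x,x)]\le Cg(E).\tag{3.7}$$

PROOF. *Step 1: a partition of unity.* Set $E_j:=4^{-j}E$ and $\ell_j:=(2C_0/E_j)^{1/2}$ for $j\ge0$, where $C_0$ is chosen below. For small $E_*$ we have $\ell_0\ge2r$. Let $\psi(t):=\cos(\pi t/2)\mathbf 1_{\{|t|\le1\}}$, so that $\sum_{z\in\mathbb Z}\psi(t-z)^2=1$.

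Fix $k\ge0$ and put $\ell(x):=\max(\operatorname{dist}(x,S),\ell_k)$, where the distance is to the sites of $S$. For $j\ge k$ and $z\in\mathbb Z^d$, define

$$\chi_{j,z}(x):=\psi\Big(\log_2\frac{\ell(x)}{\ell_j}\Big)\prod_{a=1}^d\psi\Big(\frac{x_a}{\ell_j}-z_a\Big).$$

Then $\sum_{j\ge k,z}\chi_{j,z}^2=1$. At most $2^{d+1}$ terms are nonzero at any site, and only terms with $j=k$ are nonzero on $S$. Where $\chi_{j,z}\ne0$ we have $\ell_j/2<\ell(x)<2\ell_j$. Since $\ell(\cdot)$ is $1$-Lipschitz, it follows that

$$\sum_{j,z}\big(\chi_{j,z}(x)-\chi_{j,z}(y)\big)^2\le C\ell(x)^{-2}\qquad\text{for }|x-y|\le r.$$

The IMS localization formula [11] reads here

$$\langle u,Hu\rangle-\sum_{j,z}\langle\chi_{j,z}u,H\chi_{j,z}u\rangle=\frac12\sum_{x,y}u(x)\cdot H(x-y)u(y)\sum_{j,z}\big(\chi_{j,z}(x)-\chi_{j,z}(y)\big)^2.$$

Its right-hand side is at most $C_0\sum_{j,z}\ell_j^{-2}\|\chi_{j,z}u\|_2^2$ in absolute value, for a constant $C_0$ depending only on $H$ and $r$. This fixes $C_0$, and gives

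$$\langle u,Hu\rangle\ge\sum_{j\ge k,z}\big\langle\chi_{j,z}u,(H-E_j/2)\chi_{j,z}u\big\rangle.\tag{3.8}$$

*Step 2: counting eigenvalues.* The function $\chi_{j,z}$ is supported in the cube $Q_{j,z}:=\{x:|x-\ell_jz|<\ell_j\}$. It vanishes identically unless $\operatorname{dist}(\ell_jz,S)<3\ell_j$. For each $j$ there are at most $6^d|S|$ such $z$. Let $\mathcal N_j$ be the sum of $\mathcal N(Q_{j,z},E_j)$ over them; it does not depend on $k$.

Consider those $u\in\ell^2(D)$ for which every $\chi_{j,z}u$ is orthogonal to the eigenfunctions counted by $\mathcal N(Q_{j,z},E_j)$. They form a subspace of codimension at most $\sum_{j\ge k}\mathcal N_j$. On this subspace, (3.8) gives

$$\langle u,Hu\rangle\ge\frac14\sum_{j\ge k,z}\big\langle\chi_{j,z}u,(H+E_j)\chi_{j,z}u\big\rangle\ge\frac{E_k}4\sum_{(x,i)\in S}u^i(x)^2.\tag{3.9}$$

The nonzero eigenvalues of $G_D|_S$ are those of $G_D^{1/2}\mathbf 1_SG_D^{1/2}$. After the substitution $u=G_D^{1/2}v$, the Rayleigh quotient of this operator is $\sum_Su^i(x)^2/\langle u,Hu\rangle$. By the min–max principle, at most $\sum_{j\ge k}\mathcal N_j$ eigenvalues of $G_D|_S$ exceed $4/E_k$. As this holds for every $k\ge0$,

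$$\det G_D|_S\le(4/E)^{|S|}\,4^{\sum_{j\ge0}(j+1)\mathcal N_j}.\tag{3.10}$$

*Step 3: expectations.* For each $j$, split the cubes into $2^d$ classes according to the parity of $z$. Cubes in one class are disjoint, and for small $E_*$ they have at most $E_j^{-d}$ sites. So (3.5) applies to each class, at energy $E_j$.

Give each class at level $j$ the weight $(j+1)E_j^\eta\log16$. For small $E_*$ the total weight is at most $1$. Hölder's inequality then gives

$$\mathbb E\big[16^{\sum_j(j+1)\mathcal N_j}\big]\le2^{6^d|S|}.$$

Together with (3.10), this proves (3.6).

For (3.7), take $S=\{(x,i)\}$ and $k=0$. Suppose that all the $\mathcal N_j$ vanish. The first inequality in (3.9) and (3.2) then give $u^i(x)^2\le4g(E)\langle u,Hu\rangle$ on all of $\ell^2(D)$. That is, $G_D|_S\le4g(E)$. By (3.5), the complementary event has probability at most $2\cdot6^d\sum_j\exp(-E_j^{-\eta})$, which is at most $E^2$ for small $E_*$. By (3.6) and the Cauchy–Schwarz inequality, it contributes at most $C$ to the expectation. Since $g(E)\ge g(1)>0$, (3.7) follows. □

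Take $E=\min(E_*,f^{1/\beta})$ in (3.7) and use $g(E)\le CE^{\beta-1}$. This shows that, for every $\beta\in(0,\kappa)$, condition (3.1) implies

$$\mathbb E[\operatorname{tr}G_D(x,x)]\le Cf^{1-1/\beta}.\tag{3.11}$$

## 4. Proof of Theorem 1.1: second part.

Fix $\varepsilon>\varepsilon_c$. By Proposition 2.2, the contact set satisfies (3.1) with $f=\min(\mathrm F(\varepsilon),1)>0$. Mollifying $\mathcal H$ with an even kernel preserves admissibility, so we may assume that $\mathcal H$ is smooth.

4.1. *Resolvent estimates.* Condition on $\tau$ and let $D:=\tau^c$. Let $\mathcal L:=-\Delta_\varphi+\nabla\mathcal H\cdot\nabla_\varphi$, a nonnegative self-adjoint operator on $L^2(\mathbf P_D)$. On $L^2(\mathbf P_D;\ell^2(D))$, set $\mathcal A:=\mathcal L+\operatorname{Hess}\mathcal H$, with $\mathcal L$ acting on each coordinate. The Helffer–Sjöstrand formula [17] states that

$$\operatorname{Cov}_{\mathbf P_D}(F_1,F_2)=\langle\nabla F_1,\mathcal A^{-1}\nabla F_2\rangle.\tag{4.1}$$

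We view $\mathcal A$ as a matrix indexed by $D$, with operator entries. Its off-diagonal entries $\mathcal A(u,v)$ have norm at most $M\|H\|$, and they vanish for $|u-v|>r$. For $U\subset D$, let $R_U$ be the inverse of the compression $\mathcal A_U$. Since $\mathbf P_D$ is even, (4.1) gives

$$\big|\mathbf E_D[\varphi^i_x\varphi^j_y]\big|\le\|R_D(x,y)\|.\tag{4.2}$$

From $\mathcal A_U\ge H_U$ we get $0\le R_U\le G_U$, which is the operator form of the Brascamp–Lieb inequality [7]. Let $\sigma_U(x)$ be the largest diagonal entry of the matrix $G_U(x,x)$. Then

$$\|R_U(x,y)\|\le n\max\big(\sigma_U(x),\sigma_U(y)\big).\tag{4.3}$$

We also need a Combes–Thomas estimate [10]: if $E\le1$ and $H_W\ge E$, then

$$\|R_W(x,u)\|\le2E^{-1}e^{-c\sqrt E\,|x-u|}.\tag{4.4}$$

To prove it, let $\omega(v):=c\sqrt E\,|v-u|$. Multiplication by $e^\omega$ commutes with $\mathcal L$. By the symmetry of $\mathcal A$,

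$$\langle\xi,e^\omega\mathcal A_We^{-\omega}\xi\rangle=\langle\xi,\mathcal A_W\xi\rangle+\sum_{v\ne v'}\big[\cosh(\omega(v)-\omega(v'))-1\big]\langle\xi_v,\mathcal A(v,v')\xi_{v'}\rangle.$$

For small $c$ this is at least $\frac E2\|\xi\|^2$. Hence $\|e^\omega R_We^{-\omega}\|\le2/E$, which gives (4.4).

Finally, let $x\in W\subset U$ and $y\in U\setminus W$. Block inversion gives two identities, with sums over $u\in W$ and $v\in U\setminus W$:

$$R_U(x,y)=-\sum_{u,v}R_W(x,u)\,\mathcal A(u,v)\,R_U(v,y),\tag{4.5}$$

$$R_U(x,y)=-\sum_{u,v}R_U(x,u)\,\mathcal A(u,v)\,R_{U\setminus W}(v,y).\tag{4.6}$$

The second one removes $W$ from the domain, as in the depleted expansions of [1].

4.2. *The path expansion.* Let $E$ be small, to be fixed below, and put $L:=\lfloor E^{-2/3}\rfloor\ge r$. For $z\in\mathbb Z^d$, let $b_z:=Lz+\{0,\dots,L-1\}^d$ and $Q_z:=\bigcup_{|z'-z|\le1}b_{z'}$. We call $z$ *good* if $\mathcal N(Q_z,E)=0$, and *bad* otherwise.

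Fix $y\in D$, and write $T(U,x):=\|R_U(x,y)\|$ when $x,y\in U$. Let $b_z$ be the block containing $x$. There are three cases.

- *Good step: $y\notin Q_z$ and $z$ is good.* Apply (4.5) and (4.4) with $W=U\cap Q_z$. We obtain $v\in U$ such that
$$T(U,x)\le\vartheta\,T(U,v),\qquad\vartheta:=CL^dE^{-1}e^{-c\sqrt E(L-r)}.$$
- *Bad step: $y\notin Q_z$ and $z$ is bad.* Apply (4.6) and (4.3) with $W=U\cap b_z$. We obtain $u\in U\cap b_z$ and $v\in U\setminus b_z$ such that
$$T(U,x)\le CL^d\,\sigma_U(u)\,T(U\setminus b_z,v).$$
- *Stop: $y\in Q_z$.* By (4.3), $T(U,x)\le n\,\sigma_U(u)$ for some $u\in U\cap Q_z$.

In the first two cases, the index of the block containing $v$ is within distance $2$ of $z$. For small $E$ we have $\vartheta\le1/2$.

Start from $(D,x)$ with $T(D,x)>0$, and iterate. The site $y$ is never removed. There are at most $|D|$ bad steps. Each good step at least doubles $T$, which takes finitely many values. So the iteration stops, after $t$ steps say.

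It produces a path $z_0,\dots,z_t$ and the set $I\subset\{0,\dots,t-1\}$ of its bad steps. Put $k:=|I|$. The indices $z_s$, $s\in I$, are distinct, because a bad block is removed when it is first visited. Since $y\in Q_{z_t}$,

$$t\ge\frac{|x-y|}{2L}-1.\tag{4.7}$$

The iteration also produces $k+1$ factors $\sigma_{U_l}(u_l)$, where $U_l$ contains $u_l$ but none of $u_1,\dots,u_{l-1}$. Each of these factors can be large, so we estimate their product directly. Let $s_l=(u_l,i_l)$ be the coordinate at which $\sigma_{U_l}(u_l)$ is attained, and let $S:=\{s_1,\dots,s_{k+1}\}$.

Let $X$ be centered Gaussian with covariance $G_D$. Then $\sigma_{U_l}(u_l)$ is the variance of $X_{s_l}$ given the values of $X$ on $D\setminus U_l$. Conditioning on fewer coordinates increases the variance, so

$$\prod_{l=1}^{k+1}\sigma_{U_l}(u_l)\le\prod_{l=1}^{k+1}\operatorname{Var}\big(X_{s_l}\mid X_{s_1},\dots,X_{s_{l-1}}\big)=\det G_D|_S.$$

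Summing over all possible outcomes of the iteration, we obtain

$$\|R_D(x,y)\|\le\sum_{t,\,(z_s),\,I,\,S}\vartheta^{t-k}(CL^d)^{k+1}\,\mathbf 1_{\{z_s\text{ is bad for all }s\in I\}}\,\det G_D|_S.\tag{4.8}$$

The range of this sum is deterministic. The length $t$ satisfies (4.7), and there are at most $5^{dt}$ paths. The indices $z_s$, $s\in I$, are distinct. Given the path and $I$, there are at most $(n(3L)^d)^{k+1}$ sets $S$, each of cardinality $k+1$.

4.3. *Averaging over the contact set.* Among $k$ distinct indices $z$, at least $k/3^d$ have pairwise disjoint cubes $Q_z$. For small $E$ we have $|Q_z|\le E^{-d}$ and $E^\beta\le f$. By (3.5), the event in (4.8) then has probability at most $\zeta^{2k}$, where

$$\zeta:=\big(2\exp(-E^{-\eta})\big)^{1/(2\cdot3^d)}\le1.$$

By the Cauchy–Schwarz inequality and (3.6), the product of the indicator and the determinant has expectation at most $\zeta^k(C/E)^{k+1}$. Put $K:=CL^{2d}/E$. Summing over $S$, $I$ and the path gives

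$$\mathbb E_{\varepsilon,\Lambda}\|R_D(x,y)\|\le K\sum_{t\ge|x-y|/(2L)-1}\big[5^d(\vartheta+K\zeta)\big]^t,$$

where $t$ runs over nonnegative integers.

As $E\downarrow0$, the factor $K$ grows like a power of $1/E$, while $\vartheta$ and $\zeta$ decay faster than every power of $E$. We fix $E$, depending only on $H,r,M,\varepsilon$, so that the bracket is at most $e^{-2}$. The right-hand side is then at most $CKe^{-|x-y|/L}$. With (2.1) and (4.2), this proves Theorem 1.1. □

## 5. Proof of Theorems 1.2 and 1.4.

5.1. *Two preliminary bounds.* Let $\Gamma_D$ be the covariance matrix of $\mathbf P_D$. Then

$$M^{-1}G_D\le\Gamma_D\le G_D.\tag{5.1}$$

The upper bound follows from (4.1) and $R_D\le G_D$. For the lower bound, restrict the variational formula for $\mathcal A^{-1}$ to functions that do not depend on $\varphi$.

The next lemma shows that a few contacts cannot change the massive Green function at many sites. Let $\partial\Lambda$ be the set of sites outside $\Lambda$ within distance $r$ of $\Lambda$.

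LEMMA 5.1. *Let $D\subset\Lambda$ and $E>0$. Let $\Theta_D$ be the compression of $(H+E)^{-1}-(H_D+E)^{-1}$ to $\ell^2(\Lambda)$. Then $\Theta_D\ge0$ and*

$$\operatorname{tr}\Theta_D\le\frac nE\big(|\Lambda\setminus D|+|\partial\Lambda|\big).$$

PROOF. Formula (2.2), applied to $H+E$, gives $0\le\Theta_D\le1/E$. The difference of the two resolvents equals $(H+E)^{-1}Y$, where $Y:=1-(H+E)(H_D+E)^{-1}$. For $v\in\ell^2(\Lambda)$, the function $Yv$ is supported in $(\Lambda\setminus D)\cup\partial\Lambda$. Hence $\Theta_D$ has rank at most $n(|\Lambda\setminus D|+|\partial\Lambda|)$. □

We write $\varrho_N:=\big(\mathbb E_{\varepsilon,\Lambda_N}|\tau\cap\Lambda_N|+|\partial\Lambda_N|\big)/|\Lambda_N|$. By (2.3),

$$\limsup_{N\to\infty}\varrho_N\le\rho(M^{n/2}\varepsilon).\tag{5.2}$$

5.2. *Proof of Theorem 1.2.* Since $M^{n/2}\varepsilon<\varepsilon_c$, (5.2) gives $\varrho_N\to0$. This is the first claim.

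Now suppose that $\det h$ has a zero, and fix $E>0$. There is a finitely supported unit vector $v$ with $\langle v,(H+E)^{-1}v\rangle\ge1/(2E)$. Let $v_z$ run over the translates of $v$ supported in $\Lambda_N$. There are $(1+o(1))|\Lambda_N|$ of them, and

$$\sum_z\langle v_z,\Theta_Dv_z\rangle\le\|v\|_1^2\operatorname{tr}\Theta_D.$$

By Lemma 5.1, the right-hand side has expectation $o(|\Lambda_N|)$. Since $G_D\ge(H_D+E)^{-1}$, (5.1) shows that the covariance matrix of $\mathbb P_{\varepsilon,\Lambda_N}$ has norm at least $1/(2ME)-o(1)$. This norm is at most the largest absolute row sum. As $E$ is arbitrary, the theorem follows. □

5.3. *Proof of Theorem 1.4: lower bound on the free energy.* For $\beta\in(0,1]$, put $\gamma(\beta):=n(1-\beta)/(2\beta)$. Then $\gamma(\beta)<1$ exactly when $\beta>\kappa_*$, and $\nu=1/(1-\gamma(\kappa))$.

Assume $\kappa>\kappa_*$. Fix $\beta\in(\kappa_*,\kappa)$, write $\gamma=\gamma(\beta)$, and work in the Gaussian case. Let $A\subset\Lambda$ be a Bernoulli set of density $s\le1/2$, with expectation $\mathrm E_s$, and let $D=\Lambda\setminus A$. The set $D^c$ satisfies (3.1) with $f=s$. Put $\Phi(s):=\mathrm E_s\log(Z_D/Z_\Lambda)$. Differentiating, and then using Jensen's inequality and (3.11), we get

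$$\Phi'(s)=-\frac12\sum_{x\in\Lambda}\mathrm E_s\big[\log\det(2\pi G_D(x,x))\,\big|\,x\in D\big]\ge|\Lambda|(\gamma\log s-C).$$

Hence $\Phi(s)\ge|\Lambda|s(\gamma\log s-C)$.

We have $\mathcal Z_{\varepsilon,\Lambda}/\mathcal Z_{0,\Lambda}=\sum_A\varepsilon^{|A|}Z_{\Lambda\setminus A}/Z_\Lambda$. Apply Jensen's inequality to this sum with respect to the Bernoulli law, whose entropy is at least $-|\Lambda|s\log s$. This gives

$$\mathrm F(\varepsilon)\ge s\big[\log\varepsilon-(1-\gamma)\log s-C\big].$$

For $\varepsilon\le1$, choose $s=c\,\varepsilon^{1/(1-\gamma)}$, with $c$ so small that the bracket is at least $1$. Then

$$\mathrm F(\varepsilon)\ge c\,\varepsilon^{1/(1-\gamma(\beta))},\qquad\kappa_*<\beta<\kappa.\tag{5.3}$$

This proves part (i).

5.4. *Proof of Theorem 1.4: upper bound on the contact density.* Let the symbol be scalar with $\kappa<1$. Fix $\beta\in(\kappa,1)$ and write $\gamma=\gamma(\beta)$. Then $g(E)\ge cE^{\beta-1}$ for $E\le1$. We again work in the Gaussian case.

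For $x\in D$, the matrix $G_D(x,x)$ is a multiple of the identity, with trace $t_x\ge c_0:=1/\|H\|$. By (2.1),

$$\mathcal P_{\varepsilon,\Lambda}(x\in\tau)=C\varepsilon\,\mathbb E_{\varepsilon,\Lambda}\big[\mathbf 1_{\{x\in D\}}\,t_x^{-n/2}\big],\qquad x\in\Lambda.\tag{5.4}$$

Given $s\ge c_0$, take $E=c\,s^{-1/(1-\beta)}$, with $c$ so small that $E\le1$ and $g(E)\ge2s$. A site with $t_x\le s$ satisfies $\operatorname{tr}\Theta_D(x,x)\ge g(E)-t_x\ge s$. By Lemma 5.1, the expected fraction of such sites in $\Lambda_N$ is at most

$$\frac{n\varrho_N}{Es}=C\varrho_N\,s^{n/(2\gamma)}.$$

Average (5.4) over $\Lambda_N$, write $t^{-n/2}=\frac n2\int_t^\infty s^{-n/2-1}ds$, and let $N\to\infty$. With $\rho=\rho(\varepsilon)$, we obtain

$$\rho\le C\varepsilon\int_{c_0}^\infty\min\big(1,\rho\,s^{n/(2\gamma)}\big)\,s^{-n/2-1}\,ds.\tag{5.5}$$

If $\kappa<\kappa_*$, choose $\beta<\kappa_*$, so that $\gamma>1$. Then (5.5) gives $\rho\le C\varepsilon\rho$, which forces $\rho(\varepsilon)=0$ for small $\varepsilon$. This proves part (ii).

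If $\kappa>\kappa_*$, then $\gamma<1$ and the integral in (5.5) is at most $C\rho^\gamma$. Hence

$$\rho(\varepsilon)\le C\varepsilon^{1/(1-\gamma(\beta))},\qquad\kappa<\beta<1.\tag{5.6}$$

5.5. *Proof of Theorem 1.4: the exponents.* Let $\beta\to\kappa$ in (5.3) and (5.6). When $\kappa=1$, use the bound $\rho(\varepsilon)\le C\varepsilon$ in place of (5.6). By (2.4), we get $\mathrm F(\varepsilon)=\varepsilon^{\nu+o(1)}$. Proposition 2.2 with $B=\{0\}$ gives $\rho\ge1-e^{-\mathrm F}$, so $\rho(\varepsilon)=\varepsilon^{\nu+o(1)}$ as well.

It remains to estimate the variance for a general admissible Hamiltonian. By (5.1), Proposition 2.2 and (3.11), for every $\beta<\kappa$ and small $\varepsilon$,

$$\mathbb E_{\varepsilon,\Lambda}\big[|\varphi_x|^2\big]\le C\,\mathrm F(\varepsilon)^{1-1/\beta},$$

uniformly in $x$ and $\Lambda$. Letting $\beta\uparrow\kappa$ gives the upper bound.

For the lower bound, (5.1) and Lemma 5.1 give, for every $E>0$,

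$$\frac1{|\Lambda_N|}\sum_{x\in\Lambda_N}\mathbb E_{\varepsilon,\Lambda_N}\big[|\varphi_x|^2\big]\ge\frac{w(E)-n\varrho_N}{nME}.$$

Let $\rho':=\rho(M^{n/2}\varepsilon)=\varepsilon^{\nu+o(1)}$. The function $w$ is continuous and increasing, with $w(0+)=0$. So for small $\varepsilon$ we can choose $E$ with $w(E)=2n\rho'$, and then $E=(\rho')^{1/\kappa+o(1)}$. By (5.2), the lower limit of the averaged variance is at least

$$\frac{\rho'}{ME}=\varepsilon^{-\nu(1-\kappa)/\kappa+o(1)}.$$

This proves part (iii). □

## REFERENCES

[1] AIZENMAN, M., SCHENKER, J. H., FRIEDRICH, R. M. and HUNDERTMARK, D. (2001). Finite-volume fractional-moment criteria for Anderson localization. *Comm. Math. Phys.* **224** 219–253.

[2] ARNOLD, V. I., GUSEIN-ZADE, S. M. and VARCHENKO, A. N. (1988). *Singularities of Differentiable Maps* **II**. Birkhäuser, Boston.

[3] BISKUP, M. and KOTECKÝ, R. (2007). Phase coexistence of gradient Gibbs states. *Probab. Theory Related Fields* **139** 1–39.

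[4] BOLTHAUSEN, E. and BRYDGES, D. (2001). Localization and decay of correlations for a pinned lattice free field in dimension two. In *State of the Art in Probability and Statistics. IMS Lecture Notes Monogr. Ser.* **36** 134–149.

[5] BOLTHAUSEN, E., CIPRIANI, A. and KURT, N. (2017). Exponential decay of covariances for the supercritical membrane model. *Comm. Math. Phys.* **353** 1217–1240.

[6] BOLTHAUSEN, E. and VELENIK, Y. (2001). Critical behavior of the massless free field at the depinning transition. *Comm. Math. Phys.* **223** 161–203.

[7] BRASCAMP, H. J. and LIEB, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. *J. Funct. Anal.* **22** 366–389.

[8] CARAVENNA, F. and DEUSCHEL, J.-D. (2008). Pinning and wetting transition for $(1+1)$-dimensional fields with Laplacian interaction. *Ann. Probab.* **36** 2388–2433.

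[9] CARAVENNA, F. and DEUSCHEL, J.-D. (2009). Scaling limits of $(1+1)$-dimensional pinning models with Laplacian interaction. *Ann. Probab.* **37** 903–945.

[10] COMBES, J.-M. and THOMAS, L. (1973). Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* **34** 251–270.

[11] CYCON, H. L., FROESE, R. G., KIRSCH, W. and SIMON, B. (1987). *Schrödinger Operators*. Springer, Berlin.

[12] DEUSCHEL, J.-D. and VELENIK, Y. (2000). Non-Gaussian surface pinned by a weak potential. *Probab. Theory Related Fields* **116** 359–377.

[13] DUNLOP, F., MAGNEN, J., RIVASSEAU, V. and ROCHE, P. (1992). Pinning of an interface by a weak potential. *J. Statist. Phys.* **66** 71–98.

[14] GEBERT, M. and ROJAS-MOLINA, C. (2021). Lifshitz tails for random diagonal perturbations of Laurent matrices. arXiv:2108.03663.

[15] GEORGII, H.-O., HÄGGSTRÖM, O. and MAES, C. (2001). The random geometry of equilibrium phases. In *Phase Transitions and Critical Phenomena* **18** 1–142. Academic Press, San Diego.

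[16] GRIMMETT, G. R. and PIZA, M. S. T. (1997). Decay of correlations in random-cluster models. *Comm. Math. Phys.* **189** 465–480.

[17] HELFFER, B. and SJÖSTRAND, J. (1994). On the correlation for Kac-like models in the convex case. *J. Statist. Phys.* **74** 349–409.

[18] IOFFE, D. and VELENIK, Y. (2000). A note on the decay of correlations under $\delta$-pinning. *Probab. Theory Related Fields* **116** 379–389.

[19] KLOPP, F. and WOLFF, T. (2002). Lifshitz tails for 2-dimensional random Schrödinger operators. *J. Anal. Math.* **88** 63–147.

[20] LEDOUX, M. and TALAGRAND, M. (1991). *Probability in Banach Spaces*. Springer, Berlin.

[21] SAKAGAWA, H. (2018). Localization of a Gaussian membrane model with weak pinning potentials. *ALEA Lat. Am. J. Probab. Math. Stat.* **15** 1123–1140.

[22] SCHWEIGER, F. (2021). Pinning for the critical and supercritical membrane model. *Probab. Math. Phys.* **2** 745–820.

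[23] THOMA, E. (2021). Thermodynamic and scaling limits of the non-Gaussian membrane model. arXiv:2112.07584.
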